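# Ellipses are isolated among billiard tables that are integrable in a thin annulus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix any nonempty open interval of rotation numbers. We prove that a table close to an ellipse, whose symplectic billiard is rationally integrable on that interval, is an ellipse. The same holds for outer billiards, and for Birkhoff billiards near the circle. In all three cases the linearized statement is false for short intervals. The proof passes to a formal limit and then uses a $p$-adic argument to spread integrability from the given interval to the other rotation numbers.

## 1. Introduction

A *table* is a convex domain whose support function $P$ is $C^2$ and satisfies $P+P''>0$. Its symplectic, outer and Birkhoff billiards are exact area-preserving twist maps.

Let $I\subset(0,\frac12)$ be a nonempty open interval. Call a billiard **$I$-integrable** if, for every rational $\rho\in I$, it has a non-contractible invariant circle consisting of periodic points of rotation number $\rho$. By Birkhoff's theorem such circles are Lipschitz graphs.

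This holds whenever some annulus is continuously foliated by non-contractible invariant circles whose rotation numbers cover $I$. Indeed, disjoint invariant circles have different rotation numbers. So the leaf of rotation number $a/d$ is a limit both of leaves on which $d$ steps always make more than $a$ turns, and of leaves on which they always make fewer.

The Birkhoff conjecture predicts that integrable tables are ellipses.

**Previous results for symplectic and outer billiards.**

- Baracco and Bernardi [BB] proved the conjecture for symplectic billiards when the *whole* phase space is foliated, following Bialy's theorem [B1] for Birkhoff billiards. Bialy [B2] proved the analogue for outer billiards.
- Baracco, Bernardi and Nardi [BBN] treated centrally symmetric symplectic billiards foliated from a boundary of phase space up to a circle of 4-periodic points.
- Tsodikovich [T] treated symplectic billiards near an ellipse, assuming periodic circles of rotation number $1/q$ for all $q\ge3$.

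Each of these results needs invariant circles across a large, prescribed range of rotation numbers.

**Previous results for Birkhoff billiards.**

- Local rigidity from the rotation numbers $1/q$, $q\ge3$, is due to Avila, De Simoi and Kaloshin [ADK] and to Kaloshin and Sorrentino [KS].
- Following Huang, Kaloshin and Sorrentino [HKS], Koval [K] proved the *strong* local version, with $I=(0,1/q_0)$, near almost every ellipse.
- Two recent OpenAI preprints [O] prove the global conjecture for smooth tables foliated next to the boundary.
- Huang [H] proved local rigidity for an arbitrary interval $I$ near every *noncircular* ellipse. His theorem explicitly excludes the circle.

**Theorem 1.** *For every nonempty open interval $I\subset(0,\frac12)$ there are $l\in\mathbb N$ and $\varepsilon_0>0$ with the following property. If $\|P-1\|_{C^l}<\varepsilon_0$ and the symplectic, the outer or the Birkhoff billiard of the table is $I$-integrable, then the table is an ellipse.*

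Symplectic and outer billiards commute with affine maps, so we obtain:

**Corollary 2.** *For symplectic and outer billiards and every $I$, every ellipse has a $C^l$-neighbourhood in which all $I$-integrable tables are ellipses.*

Thus the strong local Birkhoff conjecture holds for these two billiards at every ellipse, and the integrable annulus may be arbitrarily thin and located anywhere. For Birkhoff billiards, Theorem 1 supplies the case missing from [H]. The theorem is local, and $l,\varepsilon_0$ depend ineffectively on $I$. We do not prove the global conjecture.

**Method.** At the circle, the $n$-th Fourier mode of a perturbation is detected to first order only by the rotation numbers $a/n$. A short interval can miss arbitrarily many modes, so no linear argument can work.

We rescale a sequence of counterexamples to a formal table with only positive frequencies (§6), as in the semi-standard map of Greene and Percival [GP]. For such a table, integrability is an algebraic condition on the Fourier coefficients. The main step, Theorem 4, shows that it spreads from $I$ to every rotation number at which the unperturbed action is not critical. Galois conjugation of rotation numbers was used for a linearized problem by Koval [K]. The $p$-adic integrality argument for the nonlinear problem is the new ingredient.

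Throughout, we shrink $I$ so that $\bar I\subset(0,\frac12)$ and fix an integer $N>1/|I|$. For each $n>N$, some fraction $a/n$ lies in $I$.

## 2. The three billiards

We label the models (S), (O) and (B). An orbit is a sequence of angles $\psi_k$ with steps $\delta_k=\psi_{k+1}-\psi_k$. In (S) and (O) these are the normal angles at the successive boundary points, and $0<\delta_k<\pi$. In (B) they are the normal angles of the successive chords, $0<\delta_k<2\pi$, and the impact points have normal angles $m_k=\psi_k+\delta_k/2$.

Put $R=P+P''$. The reflection law is

$$Y^+(\psi_k,\delta_k)=Y^-(\psi_k,\delta_{k-1}),\tag{2.1}$$

where $Y^\pm(\psi,\delta)$ equals, respectively,

$$\int_0^\delta R(\psi\pm t)\sin t\,dt,\qquad \int_0^\delta R(\psi\pm t)\frac{\sin(\delta-t)}{\sin\delta}\,dt,\qquad \int_0^{\delta/2}R(\psi\pm t)\sin t\,dt .$$

In (S) and (B), this says that two boundary points are equally far from the tangent line with normal $\psi_k$. In (O), it says that two tangent segments have equal length.

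With $P_k=P(\psi_k)$ and $\delta=\psi_1-\psi_0$, generating functions $L(\psi_0,\psi_1)$ are:

- (S): $(P_0P_1+P_0'P_1')\sin\delta+(P_0P_1'-P_0'P_1)\cos\delta$;
- (O): $\big(2P_0P_1-(P_0^2+P_1^2)\cos\delta\big)/(2\sin\delta)$;
- (B): $2P(m_0)\sin(\delta/2)$, as in [BM].

Indeed, $\partial_2L(\psi_{-1},\psi_0)+\partial_1L(\psi_0,\psi_1)$ is $Y^+-Y^-$ multiplied by $R$, by $-\frac12(Y^++Y^-)$ and by $1$, respectively. Hence the billiard map preserves $\Omega=\partial_1\partial_2L\,d\psi_0\wedge d\psi_1$. The action $\sum L$ is stationary at periodic orbits, and so is constant along Lipschitz families of them.

For $P=1$ write $Y^\pm=J(\delta)$ and $L=\beta(\delta)$. The kernels above are positive, so

$$Y^\pm=J(\delta)\big(1+O(\|P-1\|_{C^2})\big).\tag{2.2}$$

The functions $Y^\pm$ are linear in $P$. For $P=e^{in\psi}$ write $Y^+-Y^-=J'(\delta)\ell_n(\delta)e^{in\psi}$. Integration gives:

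| | $J$ | $\beta$ | $\ell_n$ |
|---|---|---|---|
| (S) | $1-\cos\delta$ | $\sin\delta$ | $2i(n\cos n\delta-\sin n\delta\cot\delta)$ |
| (O) | $\tan\frac\delta2$ | $\tan\frac\delta2$ | $4i\cos^2\frac\delta2\,\big(\frac{\sin n\delta}{\sin\delta}-n\big)$ |
| (B) | $1-\cos\frac\delta2$ | $2\sin\frac\delta2$ | $4i\big(n\cos\frac{n\delta}2-\sin\frac{n\delta}2\cot\frac\delta2\big)$ |

If $e^{in\delta}=1$ and $\sin\delta\ne0$, then, respectively,

$$\ell_n=2in,\qquad \ell_n=-4in\cos^2\tfrac\delta2,\qquad \ell_n=\pm4in.\tag{2.3}$$

## 3. Formal tables

Put $z=e^{i\psi}$ and $r=e^{i\delta/2}$. We regard $J,\beta,\ell_n$ as functions of $r$, while primes on them still denote $d/d\delta$. They lie in the ring

$$\Lambda=\mathbb Z[i,\tfrac12][r^{\pm1},(r^4-1)^{-1}],$$

in which $J'$ and $\beta''$ are units.

A *formal table* is a series $P=1+g$, where $g=\sum_{n\ge1}g_nz^n\in\mathbb C[[z]]$. Then $Y^\pm$ and $L$ are power series in $z$ over $\Lambda[g_1,g_2,\dots]$. Since $J'$ is a unit, (2.1) defines over the same ring a formal map

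$$T(z,r)=(zr^2,\ r+O(z)).$$

The variational identities of §2 remain valid. In particular $T$ preserves $\Omega$, which is a unit times $dz\wedge dr/z$.

A root of unity $\zeta$ with $\zeta^4\ne1$ is **good** if some formal curve $r=\zeta+O(z)$ is fixed pointwise by $T^d$, where $d$ is the order of $\zeta^2$.

Let $\omega=e^{ih/2}$ be an indeterminate. We seek $U(w)=1+\sum_{n\ge1}c_n(\omega)w^n$ such that $T$ acts by $w\mapsto\omega^2w$ on the curve

$$z=wU(w)^2,\qquad r=\omega\,U(\omega^2w)/U(w).\tag{3.1}$$

Substitute this in (2.1), divide by $J'(\omega)$, and take the coefficient of $w^n$:

$$\Delta_nc_n+\ell_ng_n+Q_n=0,\qquad \Delta_n=-2i(\omega^n-\omega^{-n})^2.\tag{3.2}$$

Here $Q_n$ is a polynomial in the $g_m,c_m$ with $m<n$, with coefficients in $\Lambda$ (in the variable $\omega$). It is homogeneous of weight $n$ when $g_m$ and $c_m$ have weight $m$. Thus the $c_n$ are uniquely determined rational functions, with poles only at $0$, $\infty$ and roots of unity.

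**Every $c_n$ is regular at $\omega=1$.** To see this, treat the $g_m,c_m$ as constants and let $h\to0$. The two steps in (2.1) are $O(h)$ and differ by $O(h^2)$, while $Y^\pm=J(\delta)(R+O(\delta))$. Therefore $Y^+-Y^-=O(hJ)=O(h^2J')$. So $\ell_n$ and the coefficients of $Q_n$ vanish at least to second order at $\omega=1$, where $\Delta_n$ has exactly a double zero. The assertion follows by induction.

Write the curve (3.1) as a graph $r=\Gamma(z,\omega)=\omega+\sum_{n\ge1}\Gamma_n(\omega)z^n$. Each $\Gamma_n$ is a polynomial in $\omega$ and $c_1,\dots,c_n$.

**Lemma 3.** *For a root of unity $\zeta$ with $\zeta^4\neq1$, the following are equivalent: (a) $\zeta$ is good; (b) all $c_n$ are regular at $\zeta$; (c) all $\Gamma_n$ are regular at $\zeta$. When they hold, $T^d$ fixes the curve $r=\Gamma(z,\zeta)$ pointwise.*

*Proof.* (a)⇒(b). Let $y$ be $r$ minus the series defining the fixed curve. The map $T^d$ fixes both $y=0$ and $z=0$ pointwise. Invariance of $\Omega$ forces its Jacobian to equal $1$ on $y=0$. Hence

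$$T^d(z,y)=\big(z(1+yA),\ y+y^2zB\big),\qquad A,B\in\mathbb C[[z,y]].$$

Put $\omega=\zeta+t$ and $q=\omega^{2d}=1+tA(0,t)$. Consider a curve $(z,y)=(wX,tZ)$ with $X,Z=1+O(w)$. The map $T^d$ acts on it by $w\mapsto qw$ exactly when

$$\frac{Z(qw)-Z(w)}t=wXZ^2B(wX,tZ),\qquad \frac{qX(qw)-X(w)}t=XZA(wX,tZ).$$

At order $w^n$ these equations determine first $Z_n$ and then $X_n$, by division by $(q^n-1)/t$ and $q(q^n-1)/t$. Both are units of $\mathbb C[[t]]$. So the unique solution over $\mathbb C((t))$ has coefficients in $\mathbb C[[t]]$. The curve (3.1) is such a solution with $X=U^2$, which proves (b).

(b)⇒(c) is immediate.

(c)⇒(a). Near $(0,\zeta)$ we may use $(z,\omega)$ as formal coordinates, and $T$ preserves $\omega$. Write $\Omega=a(z,\omega)\,dz\wedge d\omega/z$, with $a$ a unit. On $\omega=\zeta$, the map $T$ preserves $a(z,\zeta)\,dz/z$. It is therefore linear in a coordinate $u$ for which this form is a constant multiple of $du/u$. Its multiplier is $\zeta^2$, so $T^d$ is the identity there. ∎

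In particular,

$$g_n=-Q_n(\zeta)/\ell_n(\zeta)\qquad\text{if $\zeta$ is good and }\zeta^{2n}=1.\tag{3.3}$$

The right side depends only on $\zeta$ and $g_1,\dots,g_{n-1}$.

## 4. Integrability spreads

Let $\mathcal I=\{e^{\pi i\rho}:\rho\in I\cap\mathbb Q\}$.

**Theorem 4.** *Suppose every element of $\mathcal I$ is good. Then every root of unity $\zeta$ with $\zeta^4\ne1$ and $\beta'(\zeta)\ne0$ is good.*

Besides standard commutative algebra, we use two classical results.

- *Cassels' embedding theorem* [C]. Given a finitely generated field of characteristic zero and finitely many nonzero elements of it, there are infinitely many primes $p$ for which the field embeds in $\mathbb Q_p$ with these elements mapping to units.
- *The Pólya–Vinogradov inequality.* The sum of a nontrivial character mod $p$ over an interval has modulus at most $\sqrt p\log p$.

*Proof.* Suppose $\zeta$ is not good. By Lemma 3, for some $m$,

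$$\Gamma_m(\omega)=(\omega-\zeta)^{-\nu}A(\omega)/B(\omega),$$

with $\nu\ge1$ and polynomials $A,B$ not vanishing at $\zeta$.

Apply Cassels' theorem to the field generated by $i,\zeta,g_1,\dots,g_N$ and the coefficients of $A,B$. We arrange that all these numbers are $p$-adic integers, and that $A(\zeta)$, $B(\zeta)$ and $\beta'(\zeta)$ are units. Take $p$ larger than $N$, $4/|I|$ and the order of $\zeta$, and such that $\sqrt p\log p<p|I|/2-1$.

Extend the embedding to the algebraic closure of this field in $\mathbb C$, with values in $\overline{\mathbb Q}_p$. By (3.3), that algebraic closure contains every $g_n$. Let $\eta=e^{2\pi i/p}$. Since $|\eta-1|_p<1$,

$$|\Gamma_m(\zeta\eta)|_p>1.\tag{4.1}$$

We shall contradict this.

Let $\mathbb K$ be the maximal unramified extension of $\mathbb Q_p$, and let $W$ be the completion of its ring of integers. The field $\mathbb K$ contains all roots of unity of order prime to $p$, and these are distinct mod $p$. Also $\operatorname{Gal}(\mathbb K(\mu_{p^e})/\mathbb K)=(\mathbb Z/p^e)^\times$.

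**Step 1: every $g_n$ lies in $\mathbb K$.** Let $n>N$ and assume this for smaller indices. Then $Q_n/\ell_n\in\mathbb K(\omega)$.

If $p\nmid n$, apply (3.3) at some $\xi\in\mathcal I$ with $\xi^{2n}=1$. This $\xi$ lies in $\mathbb K$, so $g_n$ does too.

If $p\mid n$, apply (3.3) at $\eta^a$ for every $a$ with $2a/p\in I$. It shows that $g_n\in\mathbb K(\eta)$ is fixed by every ratio $a/a'\in\mathbb F_p^\times$ of two such integers. These ratios generate $\mathbb F_p^\times$. Otherwise a nontrivial character would be constant on at least $p|I|/2-1$ consecutive integers, contrary to Pólya–Vinogradov. Hence $g_n\in\mathbb K$.

**Step 2: every root of unity of order divisible by $p$ is good.** Its conjugates over $\mathbb K$ are the products of one fixed root of order prime to $p$ with all primitive $p^e$-th roots, for some $e\ge1$. On the complex unit circle these conjugates have gaps at most $4\pi/p<\pi|I|$. So one of them lies in $\mathcal I$. By Step 1, $c_n\in\mathbb K(\omega)$, so condition (b) of Lemma 3 is invariant under conjugation.

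**Step 3: every $g_n$ lies in $W$.** Let $\mathcal Z$ consist of $1$ and the elements of $\mathcal I$ of order prime to $p$. For $\xi\in\mathcal Z$ put $\mathcal O_\xi=W[[\omega-\xi]]$. An element of $\Lambda$ that is regular at $\xi$ lies in $\mathcal O_\xi$. This applies to $\ell_n$ and to the coefficients of $Q_n$.

Every root of unity other than $\xi$ in the disc $|\omega-\xi|_p<1$ has order divisible by $p$. By Step 2 and regularity at $\xi$, the rational function $c_n$ has no pole in this disc. Its denominator, normalized to equal $1$ at $\xi$, is therefore a unit of $\mathcal O_\xi$. Hence $c_n\in\mathcal O_\xi[1/p]$.

We prove by induction that $g_n\in W$ and $c_n\in\mathcal O_\xi$ for all $\xi\in\mathcal Z$. The induction hypothesis gives $Q_n\in\mathcal O_\xi$. The ring $\mathcal O_\xi/p$ is a domain in which $\Delta_n\ne0$. So (3.2) gives $c_n\in\mathcal O_\xi$ as soon as $g_n\in W$. There are three cases.

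- If $n\le N$, then $g_n\in W$ by our choice of embedding.
- If $n>N$ and $p\nmid n$, use (3.3) at some $\xi\in\mathcal I$ with $\xi^{2n}=1$. Then $\xi\in\mathcal Z$, and $\ell_n(\xi)$ is a unit by (2.3).
- Suppose $p^e$ exactly divides $n$, with $e\ge1$, and $g_n\notin W$. Work in $\mathcal O_1$. The identity $\Delta_n\,(c_n/g_n)=-\ell_n-Q_n/g_n$ shows that $c_n/g_n\in\mathcal O_1$, and then that $\Delta_n$ divides $\ell_n$ mod $p$. Now $\Delta_n$ mod $p$ vanishes to order $2p^e$ at $\omega=1$. By the table in §2, $\ell_n$ mod $p$ is a unit times $(\omega^{2n}-1)/(\omega-1)$, which vanishes to order $p^e-1$. This is a contradiction.

**Step 4: the periodic curve through $(0,\zeta\eta)$ has integral coefficients.** Let $d$ be the order of $\zeta^2$, and put $s=r-\zeta$ and $\mathcal A=W[[z,s]]$. Write $T^k=(z_k,r_k)$. By Step 3, $\mathcal A$ contains

$$\Theta=z_{dp}/z-1\qquad\text{and}\qquad \Sigma=\sum_{k=0}^{dp-1}L\circ T^k .$$

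If $\Phi_p$ is the cyclotomic polynomial, then

$$\Theta(0,s)=r^{2dp}-1=(\text{unit})\cdot s\,\Phi_p(r/\zeta).\tag{4.2}$$

The last factor is Eisenstein in $s$, and so is prime in $W[[s]]$.

Restriction to the curve $r=\Gamma(z,\zeta\eta)$ defines a homomorphism

$$\varphi:\mathcal A\to W[\eta][1/p][[z]].$$

The substitution converges coefficientwise because $|\zeta\eta-\zeta|_p<1$. By Step 2 this curve consists of $dp$-periodic points, so $\varphi(\Theta)=0$. The action is constant along it, so

$$\varphi(\Sigma)=dp\cdot b,\qquad b=\beta(\zeta\eta).$$

Since $\beta'(\zeta)$ is a unit, $b-\beta(\zeta)$ is a uniformizer of the totally ramified extension $W[\eta]$. Therefore

$$W[b]=W[\eta].\tag{4.3}$$

The ring $\mathcal A$ is factorial. Choose an irreducible factor $D$ of $\Theta$ with $\varphi(D)=0$, and put $\mathcal B=\mathcal A/(D)$. By (4.2) and Weierstrass preparation, $\mathcal B$ is a two-dimensional local domain, finite over $W[[z]]$. Since $\varphi$ is injective on $W[[z]]$, it is injective on $\mathcal B$. We identify $\mathcal B$ with its image. Then $b\in\mathcal B[1/p]$.

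The series $D(0,s)$ divides (4.2) and vanishes at $r=\zeta\eta$. It is not divisible by $s$. For otherwise evaluation at $z=s=0$ would give a $W$-homomorphism $\mathcal B[1/p]\to W[1/p]$. This is impossible, because $\mathcal B[1/p]$ contains $\eta$ by (4.3), whereas $\Phi_p$ has no root in $W[1/p]$.

So $D(0,s)$ is a unit times $\Phi_p(r/\zeta)$, and taking constant terms gives an isomorphism

$$\mathcal B/z\mathcal B\cong W[\eta].$$

The maximal ideal of $\mathcal B$ is thus generated by $z$ and $s$. Hence $\mathcal B$ is regular, and in particular integrally closed. The element $b\in\mathcal B[1/p]$ is integral over $W$, so it lies in $\mathcal B$. By (4.3), $W[\eta]\subset\mathcal B$.

It follows that $\mathcal B=W[\eta]+z\mathcal B$. Iterating gives $\mathcal B\subset W[\eta][[z]]$. In particular $\varphi(r)=\Gamma(z,\zeta\eta)$ has integral coefficients. This contradicts (4.1). ∎

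## 5. Classification of integrable formal tables

We first recall the Birkhoff billiard in an ellipse, in a form that also applies to formal tables. Suppose $E^2$ is a linear combination of $1$ and $e^{\pm2i\psi}$. Then $E+E''=\kappa/E^3$ for a constant $\kappa$, and

$$E(m+t)^2-\big(E(m)\cos t+E'(m)\sin t\big)^2=\kappa\sin^2t/E(m)^2 .$$

The left side depends only on the line with normal $m+t$ through the impact point $m$. Hence $\lambda=\sin(\delta_k/2)/E(m_k)$ is constant along orbits. Dividing $\Omega$ by $d\lambda$ shows that each level curve carries the invariant form

$$\frac{dm}{E\sqrt{1-\lambda^2E^2}}.\tag{5.1}$$

For the *formal ellipse* $E=(1+\alpha z^2)^{1/2}$, the level curve through $(0,e^{ih/2})$ has $\lambda=\sin(h/2)$. Put $Z=e^{im}$. By (5.1), the map on this curve is $w\mapsto e^{ih}w$, where $w=Z+O(Z^3)$ is defined by

$$\frac{dw}w=\frac{dZ}{Z\sqrt{(1+\alpha Z^2)(1-t\alpha Z^2)}},\qquad t=\tan^2\frac h2.\tag{5.2}$$

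So for the formal ellipse in (B), all roots of unity with $\zeta^4\ne1$ are good.

**Proposition 5.** *Suppose every element of $\mathcal I$ is good and $g_1=0$. In (B), $P=(1+2g_2z^2)^{1/2}$. In (S) and (O), if also $g_2=0$, then $P=1$.*

*Proof.* By Theorem 4, $e^{\pi i/n}$ is good for all $n\ge3$, except possibly for $n=4$ in (S). In (O) and (B), formula (3.3) therefore determines every $g_n$ from $g_1,g_2$. The stated solutions satisfy the same recursion, which proves these two cases.

In (S), formula (3.3) and the homogeneity of $Q_n$ show that $P$ and $U$ are series in fourth powers, and that $P=1$ if $g_4=0$. Suppose $g_4\neq0$, and rescale $z$ so that $g_4=\frac12$. In the complex linear coordinates $X=(P+iP')z$ and $X^*=(P-iP')/z$, the boundary is a graph

$$X^*=G(X)=X^{-1}+X^3+bX^7+cX^{11}+\cdots,$$

and $-2iL=X_0G(X_1)-X_1G(X_0)$.

For $h=\pi/4,\pi/6,\pi/3$, Theorem 4 gives periodic orbits $X_k=X(we^{ikh})$, where $X(w)=w\exp(uw^4+O(w^8))$. The reflection law reads $G(X_1)-G(X_{-1})=G'(X_0)(X_1-X_{-1})$. Its first nontrivial order gives $u\sin^22h+\sin^2h=0$, so $u=-1/(4\cos^2h)$.

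By stationarity, discarding the $O(w^8)$ term changes the total action by $O(w^{16})$. After discarding it, evaluate $L$ at the pair $X(we^{\mp ih/2})$. With $v=w^4$ and $\tau=\tan h$,

$$-L=(y-1)\sin\sigma+by^2\sin3\sigma+cy^3\sin5\sigma+O(v^4),\qquad \sigma=h-\tau v,\quad y=ve^{(\tau^2-1)v}.$$

The total action is constant. So the coefficient of $v^2$ vanishes when $e^{8ih}=1$, and that of $v^3$ vanishes when $e^{12ih}=1$. These coefficients are

$$(\tfrac32\tau^2-2)\sin h+b\sin3h$$

and

$$(\tfrac12\tau^4-\tfrac83\tau^2+\tfrac32)\sin h+b\big(2(\tau^2-1)\sin3h-3\tau\cos3h\big)+c\sin5h .$$

The value $h=\pi/4$ gives $b=\frac12$. Then $h=\pi/6$ gives $c=\frac23$, whereas $h=\pi/3$ gives $c=1$. This contradiction finishes the proof. ∎

## 6. From smooth tables to formal tables

Write $\hat f(n)$ for Fourier coefficients. Write $f_{>n}$ and $f_{\ge n}$ for the parts of $f$ whose frequencies have absolute value $>n$ and $\ge n$.

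### 6.1. The periodic-orbit obstruction

Let $P=1+f$, let $\rho=a/d\in I$ be in lowest terms, and put $h=2\pi\rho$. Set $\psi_k=x+kh+v_k$, with $v$ being $d$-periodic and $v_0=0$. After division by $J'(h)$, equation (2.1) becomes

$$v_{k+1}-2v_k+v_{k-1}+O(|v|^2)+(\text{a term linear in }f,f')=0.\tag{6.1}$$

Impose it for $k=1,\dots,d-1$. The inverse of the Dirichlet second difference has norm at most $d^2$ in the maximum norm. So there are constants $c,c'>0$, depending only on $I$, such that for $\|f\|_{C^2}\le cd^{-4}$ the contraction principle gives a unique solution with $|v|\le c'd^{-2}$. Let $M_\rho(f)(x)$ be the left side of (6.1) at the remaining index $k=0$. It has five properties.

**(M1)** Differentiate implicitly in $f$. Each differentiation costs one derivative of $f$ and a power of $d$. Thus the $s$-th derivative of $M_\rho:C^{s+2}\to C^0$ is $O(d^{C_s})$ when also $\|f\|_{C^{s+2}}\le1$. Hence for every $K$,

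$$M_\rho(f)=\sum_{s=1}^KM^s_\rho(f,\dots,f)+O\big(d^{C}\|f\|_{C^{K+3}}^{K+1}\big).$$

Here $C$ depends on $K$, and the $M_\rho^s$ are symmetric multilinear maps of norm $O(d^C)$.

**(M2)** By translation invariance, $M^s_\rho(e^{in_1x},\dots,e^{in_sx})$ is a multiple of $e^{i(n_1+\dots+n_s)x}$.

**(M3)** Summing the linearized equations gives $M^1_\rho(e^{inx})=d\,\ell_n(h)e^{inx}$ when $d\mid n$. For $n\ne0$ this multiplier is bounded away from zero, by (2.3).

**(M4)** If the table is $I$-integrable, then $M_\rho(f)=0$, after decreasing $c$ if necessary. Indeed, a periodic orbit of rotation number $\rho$ passes through each $x$. Its steps have mean $h$, and $J$ is increasing, so (2.2) gives $J(\delta_k)=J(h)(1+O(d\|f\|_{C^2}))$. Thus $|v|=O(d^2\|f\|_{C^2})$, and the orbit is the solution constructed above.

**(M5)** For a formal table $1+g$, the same elimination can be done order by order in $z=e^{ix}$. It yields $M_\rho(g)=\sum_sM_\rho^s(g,\dots,g)\in\mathbb C[[z]]$. If this series vanishes, then $e^{\pi i\rho}$ is good.

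### 6.2. A sequence of counterexamples

Suppose Theorem 1 fails for one of the models. Then there are non-elliptic $I$-integrable tables $P_j=1+f_j$ with $\|f_j\|_{C^j}\to0$. We suppress $j$ and pass to subsequences freely. All estimates below hold as $j\to\infty$, with the other indices fixed.

By translating and scaling, arrange that $\hat f(0)=\hat f(\pm1)=0$. In (S) and (O), arrange also that $\hat f(\pm2)=0$, by an affine map tending to the identity. This local version of the normalization in [BB] follows from the inverse function theorem: at the circle, translations and symmetric linear maps vary the five modes $|n|\le2$ independently. We still have $f\to0$ in every $C^l$.

Put

$$\sigma=\|f\|_{C^0}>0,\qquad \varepsilon=\max_{1\le n\le N}|\hat f(n)|^{1/n}\to0 .$$

**Lemma 6.** *We have $\varepsilon>0$, and $\|f_{\ge m}\|_{C^l}=O(\varepsilon^m)$ for all $m\ge1$ and all $l$.*

*Proof.* Write $u=O^*(\sigma^b)$ if $\|u\|_{C^l}=O(\sigma^{b-\eta})$ for every $l$ and every $\eta>0$. We first show that

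$$f_{>bN}=O^*(\sigma^{b+1}),\qquad b=0,1,2,\dots\tag{6.2}$$

For $b=0$ this is interpolation between $C^0$ and high $C^l$ norms.

Assume it for indices below $b$. Split $f=f^1+\dots+f^b$, where $f^i$ has the frequencies $(i-1)N<|n|\le iN$ for $i<b$, and $f^b=f_{>(b-1)N}$. Then $f^i=O^*(\sigma^i)$.

For $bN<|n|\le\sigma^{-\eta}$, with $\eta$ small, choose $\rho\in I$ with $n\rho\in\mathbb Z$. Then $d\le|n|$, so (M1)–(M4) apply. Take the $n$-th Fourier coefficient in (M1) with $K=b$. A term $M^s_\rho(f^{i_1},\dots,f^{i_s})$ with $s\ge2$ and $i_1+\dots+i_s\le b$ has only frequencies of size at most $bN$, so it contributes nothing. All other nonlinear terms, and the remainder, are $O(|n|^C\sigma^{b+1-\eta})$. By (M3), so is $\hat f(n)$.

The frequencies $|n|>\sigma^{-\eta}$ contribute less than any power of $\sigma$ to each $C^l$ norm, because $f$ is bounded in every $C^l$. Summing over $n$ and taking $\eta$ small proves (6.2).

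The case $b=1$ gives $\sigma=O(\max_{1\le n\le N}|\hat f(n)|)=O(\varepsilon)$. This proves $\varepsilon>0$ and the lemma for $m=1$.

Assume the lemma up to $m$. By (6.2), it suffices to prove $\hat f(n)=O(\varepsilon^{m+1})$ for each of the finitely many $n$ with $m<|n|\le(m+1)N$. For $|n|\le N$ this holds by the definition of $\varepsilon$.

For $|n|>N$, use (M1)–(M4) with $K=m$, splitting $f$ into $f_{\ge m}$ and its individual lower modes. A nonlinear term containing $f_{\ge m}$ is $O(\varepsilon^{m+1})$, as is the remainder. Any other contributing term has frequencies with $\sum n_i=n$. Its size is $O(\varepsilon^{\sum|n_i|})=O(\varepsilon^{m+1})$. ∎

By a diagonal argument we may assume that all the limits

$$g_n=\lim\hat f(n)/\varepsilon^n\qquad(n\ge1)$$

exist. They satisfy $\max_{n\le N}|g_n|=1$.

Fix $\rho\in I\cap\mathbb Q$ and $n\ge1$. Divide the $n$-th Fourier coefficient of $M_\rho(f)=0$ by $\varepsilon^n$, and use (M1) with $K=n$. By Lemma 6, the remainder and all terms containing $f_{>n}$ tend to zero. So do all terms containing a negative frequency, since for them $\sum|n_i|>n$. The limit is therefore the coefficient of $z^n$ in $M_\rho(g)$. By (M5), every element of $\mathcal I$ is good for $1+g$.

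In (S) and (O) we have $g_1=g_2=0$, so Proposition 5 gives $g=0$. This contradicts $\max_{n\le N}|g_n|=1$. **Theorem 1 is proved for symplectic and outer billiards.** ∎

## 7. Birkhoff billiards

In (B), Proposition 5 says that $1+g$ is a formal ellipse, necessarily with $g_2\ne0$. We subtract a true ellipse and rescale a second time.

### 7.1. Infinitesimal rigidity of the formal ellipse

**Lemma 7.** *Let $1+g=E=(1+\alpha z^2)^{1/2}$ with $\alpha\ne0$. If $\gamma\in z^3\mathbb C[[z]]$ satisfies $DM_\rho(g)\gamma=0$ for all $\rho\in I\cap\mathbb Q$, then $\gamma=0$.*

*Proof.* Rescale so that $\alpha=1$, and put $H=\gamma E=\sum_{m\ge3}H_mz^m$.

In (B), $J'(h)M_\rho$ is the $x$-derivative of the action of the configuration in §6.1. The first variation of this action is $2\sum_k\gamma(Z_k)\sin(\delta_k/2)=2\lambda\sum_kH(Z_k)$. By hypothesis it is constant. Hence, with $Z(w)$ given by (5.2), the coefficient $\Pi_n(t)$ of $w^n$ in $H(Z(w))$ satisfies

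$$\Pi_n(\tan^2\pi\rho)=0\qquad\text{if }\rho\in I,\ n\rho\in\mathbb Z.\tag{7.1}$$

The series $Z(w)$ is odd. The coefficient of $w^{m+2k}$ in $Z(w)^m$ is a polynomial in $t$ over $\mathbb Q$ of degree exactly $k$. Its leading term is obtained by omitting the factor $1+Z^2$ in (5.2), which gives $Z=w/(1+tw^2/4)$. That term is $\binom{-m}{k}(t/4)^k$.

Thus $\Pi_n$ is $H_n$ plus a $\mathbb Q[t]$-linear combination of earlier coefficients, and (7.1) determines $H_n$ for $n>N$. If $H\ne0$, its first nonzero coefficient $H_m$ therefore has $m\le N$.

Note that $\tan^2\pi\rho$ is a rational function of $e^{\pi i\rho}$ over $\mathbb Q$. Embed $\mathbb Q(H_3,\dots,H_N)$ in $\mathbb Q_p$ for a large prime $p>N$. Steps 1 and 2 of Theorem 4 apply, with (7.1) in place of (3.3). They show that every $H_n$ lies in $\mathbb K$, and that $\Pi_n(\tan^2\pi\rho)=0$ whenever $n\rho\in\mathbb Z$ and $p$ divides the denominator of $\rho$.

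So $\Pi_p$ has $(p-1)/2$ distinct zeros and degree at most $(p-3)/2$. Likewise $\Pi_{2p}$ has $p-1$ distinct zeros and degree at most $p-2$. Both vanish identically. But for the $n\in\{p,2p\}$ with the parity of $m$, the coefficient of $t^{(n-m)/2}$ in $\Pi_n$ is a nonzero multiple of $H_m$. This is a contradiction. ∎

### 7.2. The difference from an ellipse

Return to the sequence of §6.2. By the inverse function theorem there is an ellipse

$$E=1+e=\mathrm{const}\cdot(1+\alpha e^{2i\psi}+\bar\alpha e^{-2i\psi})^{1/2}$$

with $\hat e(0)=0$ and $\hat e(2)=\hat f(2)$. Here $\alpha/\varepsilon^2\to2g_2$. So $e$ satisfies the bounds of Lemma 6 and has the same formal limit $g$ as $f$.

Put $F=f-e$ and $\nu=\|F\|_{C^0}>0$. The function $F$ has no modes with $|n|\le2$.

**Lemma 8.** *Along a subsequence, for all $K,l$ there is $n$ with $\|F_{>n}\|_{C^l}=O(\nu\varepsilon^K)$.*

*Proof.* If $\nu\ge\varepsilon^{K_0}$ along a subsequence for some $K_0$, this follows from the bounds of Lemma 6 for $f$ and $e$. So assume that $\nu=O(\varepsilon^K)$ for every $K$. We use orbit sums as in [ADK, KS], and a fixed reference rotation as in [H].

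Let $\theta_h(m)$ be the normalized primitive of (5.1) on the invariant circle of $E$ with rotation angle $h$. Expanding (5.1) in powers of $\alpha,\bar\alpha$ and solving for $\lambda$ in terms of $h$ gives

$$\theta_h(m)=m+\Xi(\alpha e^{2im},\bar\alpha e^{-2im},h),\qquad \Xi(0,0,h)=0.\tag{7.2}$$

Here $\Xi$ is a fixed function, holomorphic near $\{(0,0)\}\times2\pi\bar I$. Inverses and compositions of these maps have the same form.

*Orbit sums.* By interpolation, $\nu_1:=\|F\|_{C^2}=O(\nu^{1-\eta})$ for every $\eta>0$. Take a fixed compact annulus whose interior contains all steps in $2\pi\bar I$. There the billiard map of $E$ is $(\theta,h)\mapsto(\theta+h,h)$, and that of $P$ differs from it by $O(\nu_1)$.

Let $h=2\pi a/d\in2\pi I$, with $d\le\nu^{-\eta}$ and $\eta$ small. A periodic orbit of $P$ with this rotation has an index with $\delta_{k-1}\le h\le\delta_k$. By (2.2), $\delta_k=h+o(1)$. The $h$-coordinate drifts by $O(d\nu_1)$ in $d$ steps, so the orbit stays in the annulus. By periodicity, it lies within $O(d^2\nu_1)$ of the periodic orbit of $E$ with the same initial $\theta$. Every initial $\theta$ occurs.

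The action is linear in the support function. For each of $P$ and $E$, it is stationary and constant on that table's family of periodic orbits. Comparing the two actions gives

$$2\lambda\sum_{k=0}^{d-1}(FE)\big(\theta_h^{-1}(\theta+kh)\big)=\mathrm{const}+O(d^5\nu_1^2).\tag{7.3}$$

*Fourier estimates.* Let $h_0$ be the midpoint of $2\pi I$. For $|n|>N$ choose $h_n\in2\pi I$ with $nh_n\in2\pi\mathbb Z$ and $|h_n-h_0|\le\pi/|n|$. Let $\mu_n$ be the $n$-th Fourier coefficient of $(FE)\circ\theta_{h_n}^{-1}$. For every $l$, uniformly in $n$,

$$\mu_n=O(\nu^{3/2}|n|^{-l}).$$

This follows from (7.3) when $|n|\le\nu^{-\eta}$, with $\eta$ small in terms of $l$. For larger $|n|$ it follows from the uniform bounds on all derivatives.

Put $\Phi=(FE)\circ\theta_{h_0}^{-1}$ and $\chi_n=\theta_{h_n}\circ\theta_{h_0}^{-1}$. A change of variable gives

$$\mu_n=\hat\Phi(n)+\sum_k\hat b_n(k)\hat\Phi(n-k),\qquad b_n=e^{-in(\chi_n(\theta)-\theta)}\chi_n'(\theta)-1.\tag{7.4}$$

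Since $n(h_n-h_0)$ is bounded, (7.2) shows that $b_n$ is a holomorphic function of $(\alpha e^{2i\theta},\bar\alpha e^{-2i\theta})$ on a fixed bidisc. It is bounded uniformly in $n$ and vanishes at the origin. Hence $|\hat b_n(k)|\le(C\varepsilon)^{\max(|k|,1)}$.

Use the weights

$$\varpi(n)=(1+|n|)^{l+2}\,\varepsilon^{-\frac12\min((|n|-N)_+,\,2K)},$$

which satisfy $\varpi(n)/\varpi(n-k)\le(1+|k|)^{l+2}\varepsilon^{-|k|/2}$. The quantity $X=\sup_n\varpi(n)|\hat\Phi(n)|$ is finite, and (7.4) gives

$$X\le O(\nu)+O(\nu^{3/2}\varepsilon^{-K})+O(\varepsilon^{1/2})X.$$

Thus $X=O(\nu)$. So $\Phi$ is a trigonometric polynomial of degree at most $N+2K$ with coefficients $O(\nu)$, plus an error that is $O(\nu\varepsilon^K)$ in $C^l$.

Finally, $F=(\Phi\circ\theta_{h_0})/E$. For fixed $k$, (7.2) shows that the $n$-th Fourier coefficient of $e^{ik\theta_{h_0}}/E$ is $O((C\varepsilon)^{|n-k|})$. The lemma follows. ∎

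### 7.3. End of the proof

Lemma 8 implies $\|F\|_{C^l}=O(\nu)$ for every $l$. Both $P$ and $E$ are $I$-integrable. So, with $f_t=e+tF$ and with $\rho,K$ fixed,

$$0=M_\rho(f)-M_\rho(e)=\sum_{s=1}^Ks\int_0^1M_\rho^s(F,f_t,\dots,f_t)\,dt+O(\nu\varepsilon^K).\tag{7.5}$$

Taking $K=1$ gives $\hat F(n)=O(\nu\varepsilon)$ for each fixed $|n|>N$. With Lemma 8, this shows that

$$\tau:=\max_{3\le n\le N}|\hat F(n)|\,\varepsilon^{-n}$$

is positive and that $\nu=O(\tau)$.

We claim that $\|F_{\ge m}\|_{C^l}=O(\tau\varepsilon^m)$ for all $m,l$. This holds for $m=0$. Assume it up to $m$. By Lemma 8 it suffices to bound each fixed coefficient $\hat F(n)$ with $|n|>m$, and for $|n|\le N$ the bound holds by definition.

For $|n|>N$, use (7.5) with $K=m+1$, as in Lemma 6. A term with $s\ge2$ that contains $F_{\ge m}$ or $(f_t)_{>m}$ is $O(\tau\varepsilon^{m+1})$. Any other contributing term with $s\ge2$ has $\sum n_i=n$ and size $O(\tau\varepsilon^{\sum|n_i|})$. This proves the claim.

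Along a subsequence, the limits $\gamma_n=\lim\hat F(n)/(\tau\varepsilon^n)$ define a nonzero series $\gamma\in z^3\mathbb C[[z]]$. Divide the $n$-th coefficient of (7.5), with $K=n+1$, by $\tau\varepsilon^n$. As in §6.2, only positive frequencies survive in the limit, and each $f_t$ has formal limit $g$. Therefore $DM_\rho(g)\gamma=0$ for all $\rho\in I\cap\mathbb Q$. This contradicts Lemma 7 and completes the proof of Theorem 1. ∎
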